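\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
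\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pr}{\mathrm{pr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\begin{document}

\title{The congruence subgroup property in higher cohomological degrees
for quaternion algebras over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
Let $B$ be a quaternion algebra over a totally real field, split at exactly
$d$ real places. We study the cohomology, with finite coefficients, of the
tower of congruence subgroups of $\SL_1(B)$. In every degree below $d$ we
prove that the finite ad\`elic group acts through a finite abelian quotient,
and that it acts trivially in the Hilbert modular case. The range of degrees
is sharp. It follows that, for every prime $p$, the integral completed
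cohomology of connected Hilbert and quaternionic Shimura varieties is
finitely generated over $\Z_p$ below the middle degree.
\end{abstract}

The following notation is in force in all sections.
\begin{itemize}
\item $F$ is a totally real number field and $B$ is a quaternion algebra
over $F$. The case $B=M_2(F)$ is allowed.
\item $\Sigma$ is the set of real embeddings of $F$ at which $B$ splits, and
$d=|\Sigma|\ge 1$.
\item $\G$ is $\SL_1(B)$, viewed as a group over $\Q$, and $\A_f$ is the ring
of finite ad\`eles of $\Q$.
\item For a finite place $w$ of $F$, we write $G_w$ for the group of elements
of reduced norm $1$ in $B_w$, and $Nw$ for the size of the residue field.
\item $e=\prod_w(Nw+1)$, the product being over the finite places at which
$B$ ramifies.
\end{itemize}

\section{Introduction and Main Theorems}

\subsection{The congruence subgroup problem in higher degree}

Let $\mathfrak H$ be the upper half plane. For a compact open subgroup
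$K\subset\G(\A_f)$ put $\Gamma(K)=\G(\Q)\cap K$. Strong approximation gives
$$
 X(K):=\G(\Q)\backslash\mathfrak H^d\times\G(\A_f)/K
 =\Gamma(K)\backslash\mathfrak H^d .
$$
When $d\ge2$, the groups $\Gamma(K)$ account for all irreducible lattices in
$\SL_2(\R)^d$ up to commensurability, by Margulis' arithmeticity theorem.
The group $\G(\A_f)$ acts smoothly on
$$
 \bar H^i(\Z/n)=\varinjlim_K H^i(X(K),\Z/n).
$$
These modules govern the cohomology at all levels. Indeed, for any compact
subgroup $K'$, open or not, there is a Hochschild--Serre spectral sequence
\begin{equation}\label{HS}
 H^a(K',\bar H^b(\Z/n))\implies
 \varinjlim_{K\supset K'}H^{a+b}(\Gamma(K),\Z/n).
\end{equation}

In degree $1$, the module $\bar H^1(\Z/n)$ consists of the continuous
homomorphisms from the congruence kernel to $\Z/n$. The congruence subgroup
conjecture predicts that this kernel is central as soon as the real rank
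exceeds $1$. In that case $\G(\A_f)$ acts trivially on $\bar H^1(\Z/n)$. The
corresponding problem in higher degree is to decide whether the action on
$\bar H^i(\Z/n)$ is trivial as soon as the real rank exceeds $i$.

There is a parallel problem for Emerton's completed cohomology
\cite{emerton}. For a prime $p$ and a compact open subgroup
$K^p\subset\G(\A_f^p)$, this is
$$
 \tilde H^i(K^p,\Z_p)=
 \varprojlim_s\varinjlim_{K_p}H^i(X(K_pK^p),\Z/p^s).
$$
The conjectures of Calegari and Emerton \cite{CE} predict that these modules
are small below the middle degree $d$. One would like to know how small.

\subsection{Main results}

We solve both problems for Hilbert modular groups. For other quaternion
algebras we solve the second, and we solve the first up to a finite abelian
quotient.

\begin{theorem}\label{main}
Let $n\ge1$ and $i<d$. Then $\G(\A_f)$ acts on $\bar H^i(\Z/n)$ through a
finite abelian group, whose order divides both $e$ and a power of $n$. In
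particular the action is trivial if $n$ is prime to $e$, and it is trivial
for every $n$ if $B=M_2(F)$.
\end{theorem}

\begin{theorem}\label{completed}
For every prime $p$, every $K^p$ and every $i<d$, the $\Z_p$-module
$\tilde H^i(K^p,\Z_p)$ is finitely generated, and $\G(\Q_p)$ acts trivially
on it.
\end{theorem}

For the third statement, fix a maximal order of $B$. Let $\Gamma(\gn)$ be its
principal congruence subgroup of level $\gn$, and let $\nu(\gn)$ be the
number of distinct prime factors of the ideal $\gn$.

\begin{theorem}\label{betti}
For each prime $\ell$ there is a constant $c=c(B,\ell)$ such that, for all
$\gn$ and all $i<d$,
$$
 \dim H^i(\Gamma(\gn),\F_\ell)\le c\,(1+\nu(\gn))^{2i}.
$$
In particular these dimensions are bounded in each tower $\Gamma(\gn^k)$.
\end{theorem}

No prime is excluded, and there is no localization at a maximal ideal of the
Hecke algebra. The bound $i<d$ is sharp, as we show in \S\ref{examples}.

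\subsection{Three auxiliary results}\label{setup}

We treat one place at a time. Fix a finite place $w$ of $F$, lying over the
prime $p$. Fix also a prime $\ell$, which may equal $p$. Put
$\Lambda=\F_\ell$, and identify $\Lambda$ with $\mu_\ell(\C)$.

\begin{definition}
A $G_w$-module is \emph{unipotent} if it is killed by a power of the
augmentation ideal $I_w\subset\Z[G_w]$.
\end{definition}

Unipotent modules are closed under subquotients and extensions.

In order to have a moduli problem, we pass to a unitary group. Choose an
imaginary quadratic field $E\subset\C$ in which $p$ splits. Let
$x\mapsto\bar x$ be the involution of $B\otimes_\Q E$ which is the canonical
involution on $B$ and conjugation on $E$. Let $\U$ be the $\Q$-group of
elements $x$ with $x\bar x\in\GL_1$. Its derived group is $\G$, and it
carries a Shimura datum of PEL type whose components are copies of
$\mathfrak H^d$ (\S6 of \cite{deligne}). We write $S(K)$ for the associated
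complex varieties. They are proper unless $B=M_2(F)$.

We have $\U_\C=\GL_1\times\prod_\sigma\GL_2$, where $\sigma$ runs over the
real embeddings of $F$. The Hodge cocharacter is conjugate to
$\mathrm{diag}(z,1)$ in the factors with $\sigma\in\Sigma$, and is central in
the others. Its flag variety is therefore $\Fl=\prod_{\tau\in\Sigma}\PP^1$.
The tautological bundle $\cO(-1)$ on the factor $\tau$ comes from a character
of the Levi subgroup. This character also defines an automorphic line bundle
$\lambda_\tau$ on the tower $S(K)$, which is $\U(\A_f)$-equivariant.

Suppose that a prime $r$ splits in $E$. An isomorphism $\iota:\C\to\C_r$ then
embeds $E$ in $\Q_r$, and gives a decomposition compatible with the one above:
\begin{equation}\label{split}
 \U_{\Q_r}=\GL_1\times\prod_{u|r}\mathrm{Res}_{F_u/\Q_r}B_u^\times .
\end{equation}
The factor $\sigma$ of $\U_\C$ belongs to the place $u$ induced by
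$\iota\circ\sigma$.

Now fix a compact open subgroup $K^p\subset\U(\A_f^p)$. Put $S=S(K_pK^p)$,
where $K_p$ is always small enough to make the level neat. For any cohomology
group depending on $K_p$, we write $\bH^n$ for the direct limit over $K_p$.
This limit is a $G_w$-module.

\begin{theorem}\label{unip}
For $i<d$, the $G_w$-module $\bH^i(S,\Lambda)$ is unipotent.
\end{theorem}

The proof uses an auxiliary odd prime $q\ne p,\ell$ which splits completely
in $FE$. We take $q$ so large that the PEL datum is unramified at $q$, and
$K^p$ has a hyperspecial direct factor $K_q$. Fix an isomorphism
$\iota_q:\C\to\C_q$. By (\ref{split}) we may write
$$
 K_q=\Z_q^\times\times\prod_\sigma\GL_2(\Z_q).
$$
Let $K_0=\GL_2(\Z_q)$, let $K_1$ be its conjugate by
$\left(\begin{smallmatrix}0&1\\ q&0\end{smallmatrix}\right)$, and let
$K_{01}=K_0\cap K_1$. Given $\tau\in\Sigma$, we put each of these three
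groups in place of the factor $\tau$ of $K_q$. This gives a diagram of finite
\'etale maps
$$
 Y_\tau:\qquad S=S_0\xleftarrow{\ \pr_0\ }S_{01}\xrightarrow{\ \pr_1\ }S_1 .
$$
The cohomology of a sheaf on this diagram lies in an exact triangle
\begin{equation}\label{diagram}
 R\Gamma(Y_\tau,-)\to R\Gamma(S_0,-)\oplus R\Gamma(S_1,-)
 \to R\Gamma(S_{01},-).
\end{equation}
It is the cohomology of a topos, so it has cup products and Chern classes.
We define
$$
 \eta_\tau=c_1(\lambda_\tau)\in H^2(Y_\tau,\Lambda),\qquad
 \St_\tau=(\pr_{0*}\Lambda)/\Lambda,\qquad
 \St_R=\bigotimes_{\tau\in R}\St_\tau\quad(R\subset\Sigma).
$$
Each $\St_R$ is a local system on $S$. If $\tau\notin R$, it comes from a
representation of the factors of $K_q$ other than $\tau$, so it also defines
a local system on $Y_\tau$.

\begin{theorem}\label{steinberg}
For $i<d$ we have $H^i(S,\St_\Sigma)=0$.
\end{theorem}

\begin{theorem}\label{invariance}
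Let $\tau\in\Sigma$ and $R\subset\Sigma\setminus\{\tau\}$. For every $n$,
every $y\in\bH^n(Y_\tau,\St_R)$ and every $g\in G_w$, we have
$$
 \eta_\tau\cup(gy-y)=0 .
$$
\end{theorem}

Theorem \ref{invariance} is the main new ingredient. We prove it
$p$-adically, using an isomorphism $\C\to\C_p$ which matches $\tau$ with $w$.
We then apply it $q$-adically, to remove the factors of $\St_\Sigma$ from
Theorem \ref{steinberg} one by one. The class $\eta_\tau$ can carry
information from $p$ to $q$ because it is defined over $\C$, without
reference to either prime.

In \S\S\ref{mainproof}--\ref{corproof} we deduce the main results from
Theorem \ref{unip}. The geometric tools are collected in \S\ref{geometry}.
Theorem \ref{unip} is reduced to Theorems \ref{steinberg} and
\ref{invariance} in \S\ref{unipproof}, and these are proved in
\S\S\ref{steinbergproof}--\ref{invarianceproof}.

\subsection{Earlier work}

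With complex coefficients, triviality of the action below degree $d$ is
classical (see \cite{MS} and Chapter III of \cite{freitag}). In degree $1$
for $B=M_2(F)$, Theorem \ref{main} follows from Serre's solution of the
congruence subgroup problem \cite{serre}. Calegari and Emerton \cite{CEstable}
proved the analogue of Theorem \ref{completed} for $\SL_N$, when $N$ is large
compared with the degree.

For Hilbert modular varieties, Dimitrov \cite{dimitrov} and Caraiani and
Tamiozzo \cite{CT} proved that torsion cohomology is concentrated in degree
$d$ after localizing at a maximal ideal whose Galois representation has
sufficiently large image. These results do not apply at Eisenstein ideals.
Without localizing, the work of Scholze \cite{scholze} and of Hansen and
Johansson \cite{HJ} shows that completed homology in degree $i$ has
codimension at least $d-i$ over the Iwasawa algebra.

The closest result to ours is due to Pan \cite{pan}, building on his work
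with Lan \cite{LP}. It concerns Hilbert modular varieties with $p$ inverted.
He shows that the locally analytic vectors in degree $i<d$ have a finite
filtration such that, on each graded piece, at least $d-i$ of the $d$ copies
of $U(\mathfrak{sl}_2)$ act through finite-dimensional algebras. This bounds
the Gelfand--Kirillov dimension by $3i$. Theorem \ref{completed} lowers the
bound to $0$, identifies the action, and includes the torsion.

Several of our tools are borrowed. Igusa stacks were constructed by Zhang
\cite{zhang}, by Daniels, van Hoften, Kim and Zhang \cite{DHKZ}, and by Kim
\cite{kim}. Proposition \ref{product} is a formal consequence of their work.
Separating the embeddings of $F$ in this way is the plectic point of view, as
in \cite{lihuerta}. Related comparisons between quaternionic varieties appear
in \cite{TX,CT}. The proof of Theorem \ref{steinberg} follows a known pattern,
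namely Artin vanishing on affine strata, as in \cite{boyer,CS,CT}. For
modular curves, the diagram $Y_\tau$ goes back to Ihara.

\begin{question}
Does the analogue of Theorem \ref{completed} hold for every simply connected
$\Q$-simple group, in all degrees below the real rank?
\end{question}

\section{Proof of Theorem \ref{main}}\label{mainproof}

In this section and the next we assume Theorem \ref{unip}.

\begin{lemma}\label{group}
Let $M$ be a unipotent $G_w$-module killed by $n$. If $B$ splits at $w$, then
$G_w$ acts trivially on $M$. Otherwise it acts through a cyclic group, whose
order divides both $Nw+1$ and a power of $n$.
\end{lemma}

\begin{proof}
The image of $G_w$ in $\mathrm{Aut}(M)$ is nilpotent, and the order of each
of its elements divides a power of $n$. If $B$ splits at $w$ then $G_w$ is
perfect. Otherwise its abelianization is cyclic of order $Nw+1$, by a theorem
of Riehm \cite{riehm}. A nilpotent group with cyclic abelianization is
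cyclic.
\end{proof}

Fix $w$ and $i<d$. By Theorem \ref{unip} and induction on the number of prime
factors of $n$, the module $\bH^i(S,\Z/n)$ is unipotent for each $K^p$. The
conclusion of Lemma \ref{group} says that a subgroup of $G_w$ depending only
on $n$ acts trivially. It therefore passes to the limit over $K^p$, which is
$\varinjlim_KH^i(S(K),\Z/n)$.

For neat $K$ we have $\U(\Q)\cap K\subset\G(\Q)$, since arithmetic subgroups
of the torus $\U/\G$ are finite. Hence $X(K\cap\G(\A_f))$ is a connected
component of $S(K)$. Restriction to it gives a $\G(\A_f)$-equivariant
surjection
$$
 \varinjlim_KH^i(S(K),\Z/n)\to\bar H^i(\Z/n).
$$
So the conclusion of Lemma \ref{group} holds for $\bar H^i(\Z/n)$, at every
place $w$. The groups $G_w$ commute and generate a dense subgroup of
$\G(\A_f)$. Since the action is smooth, Theorem \ref{main} follows. \qed

\section{Proofs of Theorems \ref{completed} and \ref{betti}}\label{corproof}

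\begin{proof}[Proof of Theorem \ref{completed}]
Put $M^i_s=\varinjlim_{K_p}H^i(X(K_pK^p),\Z/p^s)$, and let $w|p$. Since
$p\nmid Nw+1$, the group $G_w$ acts trivially on $\bar H^b(\Z/p^s)$ for
$b<d$, by \S\ref{mainproof}. By (\ref{HS}) with $K'=K^p$, the module $M^i_s$
is unipotent for $i<d$. Lemma \ref{group} now shows that $\G(\Q_p)$ acts
trivially on it.

Next consider the spectral sequence
$$
 H^a(K_p,M^b_s)\implies H^{a+b}(\Gamma(K_pK^p),\Z/p^s).
$$
The abutment is finite, and a compact $p$-adic analytic group has finite
cohomology groups with finite coefficients \cite{lazard}. By induction on
$i<d$, the group $M^i_s=H^0(K_p,M^i_s)$ is finite. Thus
$\tilde H^i(K^p,\Z_p)$ is a pro-$p$ group. The inverse limit of the exact
sequences of finite groups $M^i_{s-1}\to M^i_s\to M^i_1$ shows that
$\tilde H^i(K^p,\Z_p)/p$ embeds in $M^i_1$. We conclude by Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}]
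All cohomology here has coefficients in $\F_\ell$, and implied constants
depend only on $B$ and $\ell$. Let $K_u(k)\subset G_u$ be the principal
congruence subgroup of level $u^k$, where $k\ge0$. We have
$\dim H^a(K_u(k))\ll1$ for $a\le d+1$. For $u\nmid\ell$ this holds because
the Sylow $\ell$-subgroups are cyclic or generalized quaternion. For $u|\ell$
it holds because $K_u(k)$ is uniform for large $k$ \cite{lazard}.

Put $t=1+\nu(\gn)$. Let $P$ and $P'$ be the closures of $\Gamma(1)$ and
$\Gamma(\gn)$ in $\prod_{u|\gn}G_u$. By the K\"unneth formula, $H^a(P)$ and
$H^a(P')$ have dimension $\ll t^a$. Let
$V^b=\varinjlim_kH^b(\Gamma(\gn^k))$, with $b<d$. By Theorem \ref{main} and
(\ref{HS}), each $G_u$ with $u|\gn$ acts unipotently on $V^b$. By Lemma
\ref{group}, $P$ acts through an $\ell$-group of order at most $e$. Hence
$\dim V^b\le e\dim(V^b)^P$.

The spectral sequence $H^a(P,V^b)\Rightarrow H^{a+b}(\Gamma(1))$ now gives
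$$
 \dim V^b\ll1+\sum_{a=2}^{b+1}t^a\dim V^{b+1-a}.
$$
By induction, $\dim V^b\ll t^{2b}$. The spectral sequence for $P'$ then gives
$\dim H^i(\Gamma(\gn))\ll\sum_{a=0}^i t^a\,t^{2(i-a)}\ll t^{2i}$.
\end{proof}

\section{Some Non-archimedean Geometry}\label{geometry}

Let $r$ be a prime which splits in $E$. Later it will be either $p$ or $q$.
Fix $\iota:\C\to C=\C_r$ and $\tau\in\Sigma$, and let $u$ be the place
induced by $\iota\circ\tau$. By (\ref{split}) we have a decomposition
$$
 \U(\A_f)=B_u^\times\times\U^u,
$$
where $\U^u$ contains $\U(\A_f^r)$. Using $\iota$, we regard complex
varieties as diamonds over $C$, and products are taken over $C$. We use the
\'etale cohomology of diamonds and v-stacks from \cite{diamonds}.

\subsection{The period map and the Igusa stack}

Let $\cS=\varprojlim_KS(K)$, the limit being taken in diamonds. For neat $K$
it is a $K$-torsor over $S(K)$. We need two results from the literature.

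\begin{theorem}[\cite{scholze}; Theorem 2.1.3 of \cite{CS}; \S4.4 of \cite{BP}]
\label{HT}
There is a $\U(\A_f)$-equivariant Hodge--Tate period map
$\pi=(\pi_\tau)_{\tau\in\Sigma}:\cS\to\Fl$, where $\U(\A_f^r)$ acts trivially
on $\Fl$. There are equivariant isomorphisms
$\pi_\tau^*\cO(-1)\cong\lambda_\tau$.

Fix a smooth projective toroidal compactification of $S(K_rK^r)$, and form
the inverse limit of its normalizations as $K_r$ shrinks. The map $\pi$ and
the isomorphisms extend to this limit, with $\lambda_\tau$ replaced by its
canonical extension. The extensions are compatible with change of $K^r$ and
refinement of the cone decomposition.
\end{theorem}

Let $\Bun_\U$ be the stack of $\U_{\Q_r}$-bundles on the Fargues--Fontaine
curve. A point of $\Fl$ is the same thing as a modification of the trivial
bundle, of a fixed minuscule type $\mu$, along the divisor $\infty$ given by
the untilt. This defines a map $\Fl\to\Bun_\U$.

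\begin{theorem}[Theorem D of \cite{kim}, extending \cite{zhang,DHKZ}]
\label{igusa}
There is a v-stack $\Igs$ over $\Bun_\U$ with an action of $\U(\A_f^r)$, and
an isomorphism
$$
 \cS\cong\Igs\times_{\Bun_\U}\Fl .
$$
The second projection is $\pi$. The group $\U(\A_f^r)$ acts through the first
factor, and $\U(\Q_r)$ acts through the second.
\end{theorem}

\subsection{The Lubin--Tate tower}\label{LT}

By (\ref{split}), a $\U$-bundle consists of a line bundle together with, for
each $u'|r$, a $B_{u'}^\times$-bundle on the base change of the curve to
$F_{u'}$. The preimage of $\infty$ in these curves is a disjoint union of
divisors $\infty_\sigma$, one for each real embedding $\sigma$.

For $\xi\in\PP^1$, let $\cE_\xi$ be obtained by modifying the trivial bundle
along $\infty_\tau$ alone, according to $\xi$. Let $\Omega\subset\PP^1$ be
the open locus on which $\cE_\xi$ is semistable. Thus
$\Omega=\PP^1\setminus\PP^1(F_u)$ if $B$ splits at $u$, and $\Omega=\PP^1$
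otherwise. At all geometric points of $\Omega$ the bundle $\cE_\xi$ is
isomorphic to one basic bundle $\cE_b$.

Let $\cM$ be the space of pairs $(\xi,\beta)$, where $\xi\in\Omega$ and
$\beta:\cE_b\cong\cE_\xi$ is the identity outside the factor $u$. It is a
torsor over $\Omega$ under the unit group $J$ of the other quaternion algebra
over $F_u$, and it has a commuting action of $B_u^\times$. In both cases
$\cM$ parametrizes modifications of length one between $\cO^2$ and a stable
bundle of rank $2$. So it is the infinite level Lubin--Tate space of height
$2$ for $F_u$ (Lecture 24 of \cite{SW}).

\begin{lemma}\label{connected}
Every locally constant function on $\cM$ is $G_w$-invariant when $u=w$.
\end{lemma}

\begin{proof}
The space $\cM$ is a disjoint union of $G_w$-stable pieces $\cM^{(k)}$,
$k\in\Z$. Each piece is a $\GL_2(\cO_{F_w})$-torsor over an open disc. Take
an open and closed subset of one piece. The stabilizer of its fibre over a
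point of the disc is an open subgroup, which varies locally constantly with
the point. Since the disc is connected, the subset comes from finite level.
At finite level, both groups act on the geometric components through their
reduced norms \cite{strauch}. Hence the subset is $G_w$-stable.
\end{proof}

When $B_u=M_2(\Q_q)$ we also need the classical description at Iwahori level
\cite{DR}. Here $J$ permutes the pieces $\cM^{(k)}$ transitively, with
compact stabilizer $J^0$. The groups $K_0$ and $K_1$ preserve each piece.
Put $\cM_\star=\cM^{(0)}/K_\star$ for $\star\in\{0,1,01\}$. Then $\cM_{01}$
is the generic fibre of the deformation space of an isogeny $\cG\to\cG'$ of
degree $q$ between one-dimensional formal groups of height $2$. The
deformation ring is
\begin{equation}\label{node}
 W[[x,x']]/(xx'-q),\qquad W=W(\bar\F_q),
\end{equation}
where $x$ and $x'$ give the action of the isogeny and of its dual on Lie
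algebras. So $\cM_{01}$ is an open annulus with coordinate $x$. The spaces
$\cM_0$ and $\cM_1$ are the open discs of deformations of $\cG$ and $\cG'$.
On them, the pullback of $\cO(-1)$ is the Lie algebra of the universal formal
group.

\subsection{A product decomposition}

\begin{proposition}\label{product}
There is a diamond $\cS'$ with an action of $J\times\U^u$, and an isomorphism
over $\cM$,
$$
 \pi_\tau^{-1}(\Omega)\times_\Omega\cM\cong\cS'\times\cM .
$$
On the right, $B_u^\times$ acts only on $\cM$, the group $\U^u$ acts only on
$\cS'$, and $J$ acts diagonally.
\end{proposition}

\begin{proof}
Let $\mu'$ be obtained from $\mu$ by making its component at $\tau$ trivial.
Modifications along disjoint divisors are independent of each other. So by
Theorem \ref{igusa}, a point of $\cS$ with values in a perfectoid space is a
triple $(z,\xi,\alpha)$. Here $z$ is a point of $\Igs$ with associated bundle
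$\cE_z$, the point $\xi$ lies in $\PP^1$, and
$\alpha:\cE_\xi\dashrightarrow\cE_z$ is a modification of type $\mu'$.

Let $\cS'$ classify pairs $(z,\alpha')$, where
$\alpha':\cE_b\dashrightarrow\cE_z$ is a modification of type $\mu'$. The
required isomorphism is
$$
 (z,\xi,\alpha,\beta)\mapsto\big((z,\alpha\beta),(\xi,\beta)\big).
$$
Taking the fibre over a $C$-point of $\cM$ identifies $\cS'$ with a fibre of
$\pi_\tau$, so $\cS'$ is a locally spatial diamond.

An element $g\in B_u^\times$ sends $(\xi,\alpha,\beta)$ to
$(g\xi,\alpha g^{-1},g\beta)$, and so fixes $\alpha\beta$. The group $\U^u$
changes only $z$ and the components of $\alpha$ outside the factor $u$. The
group $J$ acts by composition with automorphisms of $\cE_b$.
\end{proof}

\subsection{Cohomology of constant families}

\begin{lemma}\label{rigid}
Let $P$ be a proper scheme over $C$, let $\cK\in D^b(P,\Lambda)$, and let $T$
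be a locally spatial diamond over $C$. Write $f:P\times T\to T$ for the
projection. Then $Rf_*\cK$ is the constant complex with value
$R\Gamma(P,\cK)$. The case $\ell=r$ is allowed.
\end{lemma}

\begin{proof}
There is a natural map from the constant complex, and we check it on stalks.
Since $f$ is quasi-compact and quasi-separated, the stalk of $Rf_*\cK$ at a
geometric point $\mathrm{Spa}(C',C'^+)$ is the cohomology of
$P\times\mathrm{Spa}(C',C'^+)$. Huber's comparison theorem for proper
morphisms (Theorem 3.7.2 of \cite{huber}) holds for all torsion sheaves. It
identifies this stalk with $R\Gamma(P_{C'},\cK)$, which equals
$R\Gamma(P,\cK)$ by proper base change.
\end{proof}

\section{Proof of Theorem \ref{unip}}\label{unipproof}

In this section we assume Theorems \ref{steinberg} and \ref{invariance}. We
show, by descending induction on $R\subset\Sigma$, that $\bH^n(S,\St_R)$ is
unipotent for all $n<d$. The case $R=\Sigma$ is Theorem \ref{steinberg}, and
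the case $R=\emptyset$ is Theorem \ref{unip}.

Let $\tau\in\Sigma\setminus R$, and suppose that the claim holds for
$R\cup\{\tau\}$. Write $Y=Y_\tau$, $\eta=\eta_\tau$ and $L=\St_R$. Put
$$
 M^n=\bH^n(S_0,L),\qquad
 N^n=\bH^n\big(S_1,(\pr_{1*}L)/L\big).
$$
The matrix $\left(\begin{smallmatrix}0&1\\ q&0\end{smallmatrix}\right)$
exchanges $K_0$ and $K_1$, and its action commutes with $G_w$. It identifies
$N^n$ with $\bH^n(S,\St_{R\cup\{\tau\}})$. So $N^n$ is unipotent for $n<d$,
and we must prove the same for $M^n$. From (\ref{diagram}) we have an exact
sequence
\begin{equation}\label{seq1}
 \bH^n(Y,L)\to M^n\to N^n .
\end{equation}

We apply \S\ref{geometry} with $r=q$ and $\iota=\iota_q$, so that
$B_u=M_2(\Q_q)$. Since $\ell\ne q$, the algebraic and analytic cohomology
groups of the varieties $S_\star$ agree (Theorem 3.8.1 of \cite{huber}). The
level of $S_\star$ has the form $K_\star K^u$, with $K^u\subset\U^u$. As
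$G_w\subset\U^u$, all the maps below are $G_w$-equivariant in the limit over
$K_p$.

\medskip
\emph{Step 1. The supersingular locus.}
Let $\cU_\star\subset S_\star$ be the image of $\pi_\tau^{-1}(\Omega)$. These
open subsets form a diagram $\cU$. By Proposition \ref{product},
$$
 \cU_\star=(\cS'\times\cM_\star)/(J^0\times K^u).
$$
Let $\cZ$ be the v-stack $[\cS'/(J^0\times K^u)]$. We have compatible maps
$f_\star:\cU_\star\to\cZ$, and hence a map $f:\cU\to\cZ$. The local system
$L$ comes from a representation of $K^u$, so it descends to $\cZ$. Put
$Z^n=\bH^n(\cZ,L)$.

After the pro-\'etale base change $\cS'\to\cZ$, the map $f_\star$ becomes a
projection with fibre $\cM_\star$. It is therefore $\ell$-cohomologically
smooth, and $Rf_{\star!}f_\star^!\Lambda$ is locally constant and perfect.
The complex $Rf_{\star*}\Lambda$ is its dual, so it can be computed on
geometric fibres (\S\S22--24 of \cite{diamonds}). Discs are acyclic, and
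$H^1(\cM_{01},\Lambda)$ is the line spanned by the Kummer class of the
coordinate $x$. Thus $Rf_*\Lambda$ has just two non-zero cohomology sheaves.
They are $\Lambda$ in degree $0$, and the rank one local system
$R^1f_{01*}\Lambda$ in degree $2$.

We claim that $\eta$ generates the second sheaf. By Theorem \ref{HT} and
\S\ref{LT}, the restriction of $\lambda_\tau$ to a geometric fibre of $f$ is
given by the Lie algebras of $\cG$ and $\cG'$. These are trivial on the two
discs, and by (\ref{node}) the transition function on the annulus is $x$. So
$\eta$ restricts, up to sign, to the Kummer class of $x$. This proves the
claim.

It follows that $(1,\eta):\Lambda\oplus\Lambda[-2]\to Rf_*\Lambda$ is an
isomorphism, and that $R^1f_{01*}\Lambda\cong\Lambda$. Tensoring with $L$, we
obtain
\begin{equation}\label{leray}
 \bH^n(\cU,L)=Z^n\oplus\eta\,Z^{n-2},
\end{equation}
\begin{equation}\label{leray2}
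 \bH^n(\cU_0,L)=Z^n,\qquad
 \bH^n\big(\cU_1,(\pr_{1*}L)/L\big)=Z^{n-1}.
\end{equation}
In particular, multiplication by $\eta$ is injective on the summand $Z^n$ of
(\ref{leray}).

\medskip
\emph{Step 2. The ordinary locus.}
Let $O^n_\star$ be the limit over $K_p$ of the cohomology of $L$ on $S_\star$
with supports in the complement of $\cU_\star$. This complement is the image
of $\pi_\tau^{-1}(\PP^1(\Q_q))$.

The group $K_{01}$ has two orbits on $\PP^1(\Q_q)$. In a suitable coordinate
$z$, they lie in the disjoint rational open sets
$$
 \Delta_0=\{|z|\le|q|\},\qquad\Delta_1=\{|z|\ge1\}.
$$
For $\star\in\{0,1\}$, the stabilizer of $\Delta_\star$ in $K_\star$ is
$K_{01}$. Its $q+1$ translates under $K_\star$ are disjoint, and they cover
$\PP^1(\Q_q)$. Hence $\pr_\star$ maps the image of
$\pi_\tau^{-1}(\Delta_\star)$ in $S_{01}$ isomorphically onto an open
neighbourhood of $S_\star\setminus\cU_\star$.

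By excision, $O^n_{01}=O^n_0\oplus O^n_1$, and the second component of
$\pr_1^*:O^n_1\to O^n_{01}$ is the identity. So $\pr_1^*$ is injective with
cokernel $O^n_0$. In other words, $O_0^n$ is also the cohomology of
$(\pr_{1*}L)/L$ with supports in $S_1\setminus\cU_1$. Using (\ref{leray2}),
the long exact sequences of cohomology with supports on $S_1$ and on $S_0$
give exact sequences
\begin{equation}\label{seq2}
 Z^{n-2}\to O^n_0\to N^n,
\end{equation}
\begin{equation}\label{seq3}
 M^{n-1}\to Z^{n-1}\to O^n_0\to M^n\to Z^n .
\end{equation}

\medskip
\emph{Step 3. Induction on the degree.}
We prove that $O^n_0$, $Z^{n-1}$ and $M^n$ are unipotent for all $n<d$. They
vanish for $n<0$. Let $0\le n<d$, and assume that $Z^{n-2}$ and $M^{n-1}$ are
unipotent. Then $O^n_0$ is unipotent by (\ref{seq2}), and so $Z^{n-1}$ is
unipotent by (\ref{seq3}).

Choose $k\ge1$ such that $I_w^kZ^{n-2}=0$, and let $y\in I_w^k\bH^n(Y,L)$.
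By (\ref{leray}), the restriction of $y$ to $\cU$ lies in the summand $Z^n$.
By Theorem \ref{invariance} we have $\eta\cup y=0$. Since multiplication by
$\eta$ is injective on $Z^n$, the class $y$ restricts to zero on $\cU$, and
hence on $\cU_0$. By (\ref{seq3}), the image of $y$ in $M^n$ comes from
$O^n_0$.

As $O^n_0$ is unipotent, so is the image of $\bH^n(Y,L)$ in $M^n$. Finally
$M^n$ is unipotent by (\ref{seq1}). This completes both inductions. \qed

\section{Proof of Theorem \ref{steinberg}}\label{steinbergproof}

Let $\scS$ be the smooth integral model of $S$ over $W=W(\bar\F_q)$
determined by $\iota_q$ \cite{kottwitz}. Let $\scS^*$ be its minimal
compactification \cite{lan}, which is $\scS$ itself unless $B=M_2(F)$. The
$q$-divisible group of the universal abelian scheme $A$ decomposes as
$$
 A[q^\infty]=\prod_\sigma(\cG_\sigma\times\cG_\sigma^\vee)^2 .
$$
Each $\cG_\sigma$ has height $2$. It has dimension $1$ if $\sigma\in\Sigma$,
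and otherwise it is \'etale or multiplicative. By Serre--Tate theory, the
completion of $\scS$ at a closed point is the product of the one-dimensional
deformation spaces of the groups $\cG_\tau$, $\tau\in\Sigma$.

\medskip
\emph{Step 1. The strata.}
Let $D_\sigma$ be the locus in the special fibre of $\scS$ on which
$\cG_\sigma$ is not ordinary. It is empty for $\sigma\notin\Sigma$. The Hasse
invariant of $\cG_\tau$ has a simple zero on the deformation space at a
supersingular point. So the $D_\tau$ with $\tau\in\Sigma$ are smooth divisors
meeting transversally. If there are cusps, then $A$ degenerates to a torus at
each of them. The Hasse invariant of $A$ is invertible there, so each
$D_\tau$ is closed in $\scS^*$.

For $R\subset\Sigma$, let $V_R$ consist of the points of the special fibre of
$\scS^*$ which lie on $D_\tau$ exactly when $\tau\in R$. For $R\ne\emptyset$
it is smooth of pure dimension $d-|R|$.

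We claim that each $V_R$ is affine. The bundle $\det\omega_A$ is ample on the
projective scheme $\scS^*$. The stratum $V_\emptyset$ is the non-vanishing
locus of the Hasse invariant, which proves the claim for $R=\emptyset$. In
general we have
$$
 \det\omega_A=\bigotimes_\sigma\mathcal N_\sigma^{\,2},\qquad
 \mathcal N_\sigma=\det\omega_{\cG_\sigma\times\cG_\sigma^\vee}.
$$
The Hasse invariant of $\cG_\sigma\times\cG_\sigma^\vee$ is a section of
$\mathcal N_\sigma^{\,q-1}$ with zero set $D_\sigma$. On $D_\tau$, Frobenius
and Verschiebung identify each graded piece of the Hodge filtration of
$\cG_\tau$ with the $q$-th power of the other. Hence
$\mathcal N_\tau^{\,q^2-1}$ is trivial on $D_\tau$. It follows that $V_R$ is
the non-vanishing locus of a section of an ample bundle on the projective
scheme $\bigcap_{\tau\in R}D_\tau$. This proves the claim.

\medskip
\emph{Step 2. Nearby cycles.}
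Let $h_\tau:\scS_\tau\to\scS$ be the finite map which classifies finite flat
subgroups of order $q$ in $\cG_\tau[q]$. Its generic fibre is the map $\pr_0$
used to define $\St_\tau$. Its local structure is that of the modular curve
of level $\Gamma_0(q)$ \cite{DR}.

Above $D_\tau$ there is one geometric point in each fibre, with the
singularity (\ref{node}). The nearby cycles there are $\Lambda$ in each of
the degrees $0$ and $1$. Away from $D_\tau$ the scheme $\scS_\tau$ is smooth
over $W$. Its special fibre there has two pieces, according to whether the
subgroup is multiplicative or \'etale. Each maps to the complement of
$D_\tau$ by a universal homeomorphism. Therefore $R\Psi(\St_\tau)$ restricts
to $\Lambda[-1]$ on $D_\tau$, and to $\Lambda$ on the complement.

We next check that the natural map
$$
 \bigotimes_{\tau\in\Sigma}R\Psi(\St_\tau)\to R\Psi(\St_\Sigma)
$$
is an isomorphism on the special fibre of $\scS$. By the exact sequences
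defining the $\St_\tau$, we may replace each of them by either $\Lambda$ or
$h_{\tau*}\Lambda$. Nearby cycles commute with finite pushforward. So it is
enough to prove the K\"unneth formula for the nearby cycles of $\Lambda$ on a
fibre product, over $\scS$, of some of the $\scS_\tau$.

Take a closed point of this fibre product. Each supersingular factor provides
local functions $x,x'$ as in (\ref{node}). Together they define a map to a
product of copies of $\mathrm{Spec}\,W[x,x']/(xx'-q)$, which is smooth at the
point by Serre--Tate theory. The formula follows from smooth base change and
the K\"unneth formula for products over $W$ (Th\'eor\`eme 4.7 of
\cite{illusie}).

\medskip
\emph{Step 3. Vanishing.}
Let $j$ be the inclusion of $S$ in its minimal compactification, and put
$\cF=R\Psi(Rj_*\St_\Sigma)$. Since $\scS^*$ is proper, the cohomology of
$\cF$ is $H^\bullet(S,\St_\Sigma)$. It therefore suffices to prove that
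$H^i_c(V_R,\cF)=0$ for all $R$ and all $i<d$.

For $R\ne\emptyset$, Step 2 gives $\cF|_{V_R}=\Lambda[-|R|]$. The vanishing
holds because $V_R$ is smooth and affine of dimension $d-|R|$.

For $R=\emptyset$ we use the perverse $t$-structure. The functor $Rj_*$ is
left $t$-exact and $R\Psi$ is $t$-exact (\S4 of \cite{illusie}). So $\cF[d]$
lies in ${}^pD^{\ge0}$, and so does its restriction to the open stratum
$V_\emptyset$. This stratum is affine, and the vanishing is Artin's theorem
(Corollaire 4.1.2 of \cite{BBD}). \qed

\section{Proof of Theorem \ref{invariance}}\label{invarianceproof}

Write $Y=Y_\tau$, $\eta=\eta_\tau$ and $L=\St_R$. Choose an isomorphism
$\iota:\C\to C=\C_p$ such that $\iota\circ\tau$ induces the place $w$. This
is possible because $\mathrm{Aut}(\C)$ permutes the embeddings of the field
$F$ transitively. We apply \S\ref{geometry} with $r=p$ and $u=w$.

\medskip
\emph{Step 1. Compactification.}
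Choose $K_p$ so that both $y$ and $gy$ are defined at level $K_p$. If $S$ is
proper, put $\bar Y=Y$. Otherwise let $\bar Y$ be a diagram of smooth
projective toroidal compactifications, where the cone decomposition for
$S_{01}$ refines those induced from $S_0$ and $S_1$. Let $j:Y\to\bar Y$ be
the inclusion, and put $\cK=Rj_*L$. We regard $y$ and $gy$ as classes in
$H^n(\bar Y,\cK)$. We extend $\eta$ to $\bar Y$ using the canonical extension
of $\lambda_\tau$.

For $K_p'\subset K_p$, let $\bar Y(K_p')$ be the normalization of $\bar Y$ at
level $K_p'$. Let $\bar\cY$ be the inverse limit of these diagrams, and let
$\cY\subset\bar\cY$ be the preimage of $Y$. We keep the name $\cK$ for all
its pullbacks. By the proper comparison theorem and continuity of \'etale
cohomology (Proposition 14.9 of \cite{diamonds}),
$$
 H^{n+2}(\bar\cY,\cK)=\varinjlim_{K_p'}H^{n+2}(\bar Y(K_p'),\cK).
$$
This group maps to $\bH^{n+2}(Y,L)$ by restriction. So it suffices to prove
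that $\eta\cup gy=\eta\cup y$ in $H^{n+2}(\bar\cY,\cK)$.

By Theorem \ref{HT} we have a map $\pi_\tau:\bar\cY\to\PP^1$, and $\eta$ is
the pullback of $c_1(\cO(-1))$. We claim that
\begin{equation}\label{interior}
 \pi_\tau^{-1}(\Omega)\subset\cY .
\end{equation}
There is something to prove only when $B=M_2(F)$. In that case, the abelian
varieties in a punctured neighbourhood of the boundary have totally toric
reduction. Their Hodge--Tate filtration is spanned by the Tate module of the
uniformizing torus, so it is defined over $\Q_p$. Thus $\pi_\tau$ maps the
punctured neighbourhood into the closed set $\PP^1(F_w)$. By continuity it
maps the boundary there too, which proves (\ref{interior}).

\medskip
\emph{Step 2. The Gysin map of one fibre.}
Fix $m\in\cM(C)$, with image $\xi\in\Omega(C)$. Let $i:\cY'\to\bar\cY$ be the
fibre of $\pi_\tau$ over $\xi$. By (\ref{interior}) it lies in $\cY$, so
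$i^*\cK=i^*L$.

On the algebraic curve $\PP^1_C$, the class $c_1(\cO(-1))$ is minus the cycle
class of $\xi$. As a morphism in the derived category, it therefore factors
through the skyscraper sheaf at $\xi$:
$$
 \Lambda\to\Lambda_\xi\to\Lambda[2].
$$
Let $T$ be a locally spatial diamond over $C$. Pull the second arrow back to
$\bar\cY\times T$, tensor with $\cK$, and take cohomology. This gives a map
$$
 \gamma_T:H^n(\cY'\times T,i^*L)\to H^{n+2}(\bar\cY\times T,\cK),
$$
which is compatible with pullback in $T$. When $T$ is a point we write
$\gamma$, and we have
\begin{equation}\label{gysin}
 \gamma(i^*z)=\eta\cup z\qquad\text{for all }z\in H^n(\bar\cY,\cK).
\end{equation}

\medskip
\emph{Step 3. Moving the fibre.}
The level subgroups away from $p$ lie in $\U^w$, so in Proposition
\ref{product} they act only on $\cS'$. Taking quotients by them, and using
$m$ to identify $\cS'$ with the fibre over $\xi$, we obtain a map of diagrams
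$$
 \phi:\cY'\times\cM\to\cY .
$$
Since $G_w$ acts only on $\cM$, we have
$$
 \phi(-,m)=i,\qquad\phi(-,g^{-1}m)=g^{-1}\circ i .
$$
The local system $L$ comes from a representation of the level subgroups away
from $p$. Hence $\phi^*L$ is the pullback of $i^*L$ from the first factor,
compatibly with the action of $G_w$. We may therefore define
$$
 \theta=\gamma_\cM(\phi^*y)\in H^{n+2}(\bar\cY\times\cM,\cK).
$$
Recall that $gy=(g^{-1})^*y$. By (\ref{gysin}), the restrictions of $\theta$
to the fibres over $m$ and $g^{-1}m$ are
$$
 \theta_m=\gamma(i^*y)=\eta\cup y,\qquad
 \theta_{g^{-1}m}=\gamma(i^*gy)=\eta\cup gy .
$$

Lemma \ref{rigid} applies to each of the three terms of $\bar Y(K_p')$. By
(\ref{diagram}) its conclusion holds for the diagram $\bar Y(K_p')$, and by
continuity it holds for $\bar\cY$. Thus $\theta$ defines a section of the
constant sheaf on $\cM$ with value $H^{n+2}(\bar\cY,\cK)$. This section is a
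locally constant function, and its value at a $C$-point is the restriction of
$\theta$ to the fibre. By Lemma \ref{connected} it is $G_w$-invariant. Hence
$\eta\cup gy=\eta\cup y$. \qed

\section{Some Examples}\label{examples}

\subsection{The middle degree}

Let $\gn$ be a proper ideal. Cusp forms of parallel weight $2$ make
$\dim H^d(\Gamma(\gn^k),\C)$ unbounded as $k$ grows. So the bound of Theorem
\ref{betti} fails for $i=d$, for every $\ell$. The argument of
\S\ref{corproof} would give this bound if the conclusion of Theorem
\ref{main} held for $\bar H^d(\F_\ell)$. The range in Theorem \ref{main} is
therefore sharp for every $B$.

\subsection{$\SL_2$ over a field of degree at least $3$}

By Theorem \ref{betti}, the Schur multipliers $H_2(\Gamma(\gn^k),\Z)$ can be
generated by a number of elements which is independent of $k$. On the other
hand, some dependence on $\nu(\gn)$ is necessary.

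To see this, let $\ell\ge5$, and let $\gn$ be a product of distinct primes
$u$ with $Nu\equiv1\bmod\ell$. The congruence kernel is trivial \cite{serre},
so $H^1(\Gamma(\gn),\F_\ell)=0$. We therefore have an exact sequence
$$
 H^2(\Gamma(\gn),\F_\ell)^{\Gamma(1)}\to
 H^3(\SL_2(\cO_F/\gn),\F_\ell)\to H^3(\Gamma(1),\F_\ell).
$$
Each group $H^3(\SL_2(\cO_F/u),\F_\ell)$ is non-zero, so
$$
 \dim H^2(\Gamma(\gn),\F_\ell)\ge\nu(\gn)-\dim H^3(\Gamma(1),\F_\ell).
$$

\subsection{A cocompact lattice in $\SL_2(\R)^4$}

Let $F$ have degree $6$, and let $B$ be ramified at two real places and
nowhere else. Then $d=4$ and $e=1$. So $\G(\A_f)$ acts trivially on
$\bar H^i(\Z/n)$ for all $n$ and all $i\le3$, although $\G(\Q)$ has no
non-trivial unipotent elements.

\subsection{Reducible lattices}

For a product of $d\ge2$ Shimura curves the analogue of Theorem \ref{main}
fails already in degree $1$, by the K\"unneth formula. Such a product
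corresponds to replacing $F$ by a product of fields. Our proof then breaks
down at the start of \S\ref{invarianceproof}, because a given real embedding
$\tau$ can no longer be matched with every finite place $w$.

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne.
Faisceaux pervers. {\em Ast\'erisque}, 100, 1982.

\bibitem{BP} G.~Boxer and V.~Pilloni.
Higher Coleman theory. arXiv:2110.10251.

\bibitem{boyer} P.~Boyer.
Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de
Kottwitz--Harris--Taylor. {\em J. Inst. Math. Jussieu}, 18, 2019.

\bibitem{CE} F.~Calegari and M.~Emerton.
Completed cohomology---a survey. In {\em Non-abelian fundamental groups and
Iwasawa theory}, London Math. Soc. Lecture Note Ser. 393, pages 239--257, 2012.

\bibitem{CEstable} F.~Calegari and M.~Emerton.
Homological stability for completed homology. {\em Math. Ann.}, 364, 2016.

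\bibitem{CS} A.~Caraiani and P.~Scholze.
On the generic part of the cohomology of compact unitary Shimura varieties.
{\em Ann. of Math. (2)}, 186, 2017.

\bibitem{CT} A.~Caraiani and M.~Tamiozzo.
On the \'etale cohomology of Hilbert modular varieties with torsion
coefficients. {\em Compos. Math.}, 159, 2023.

\bibitem{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang.
Igusa stacks and the cohomology of Shimura varieties. arXiv:2408.01348.

\bibitem{deligne} P.~Deligne.
Travaux de Shimura. {\em S\'eminaire Bourbaki}, Exp. 389,
Lecture Notes in Math. 244. Springer, 1971.

\bibitem{DR} P.~Deligne and M.~Rapoport.
Les sch\'emas de modules de courbes elliptiques. In {\em Modular functions of
one variable II}, Lecture Notes in Math. 349. Springer, 1973.

\bibitem{dimitrov} M.~Dimitrov.
Galois representations modulo $p$ and cohomology of Hilbert modular
varieties. {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 38, 2005.

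\bibitem{emerton} M.~Emerton.
On the interpolation of systems of eigenvalues attached to automorphic Hecke
eigenforms. {\em Invent. Math.}, 164:1--84, 2006.

\bibitem{freitag} E.~Freitag.
{\em Hilbert modular forms}. Springer, 1990.

\bibitem{HJ} D.~Hansen and C.~Johansson.
Perfectoid Shimura varieties and the Calegari--Emerton conjectures.
{\em J. Lond. Math. Soc. (2)}, 108, 2023.

\bibitem{huber} R.~Huber.
{\em \'Etale cohomology of rigid analytic varieties and adic spaces}.
Vieweg, 1996.

\bibitem{illusie} L.~Illusie.
Autour du th\'eor\`eme de monodromie locale. {\em Ast\'erisque}, 223, 1994.

\bibitem{kim} D.~Kim.
Uniqueness and functoriality of Igusa stacks. arXiv:2504.15542.

\bibitem{kottwitz} R.~Kottwitz.
Points on some Shimura varieties over finite fields.
{\em J. Amer. Math. Soc.}, 5, 1992.

\bibitem{lan} K.-W. Lan.
{\em Arithmetic compactifications of PEL-type Shimura varieties}.
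Princeton Univ. Press, 2013.

\bibitem{LP} K.-W. Lan and L.~Pan.
Some vanishing results for the rational completed cohomology of Shimura
varieties. arXiv:2603.27932.

\bibitem{lazard} M.~Lazard.
Groupes analytiques $p$-adiques. {\em Publ. Math. IH\'ES}, 26, 1965.

\bibitem{lihuerta} S.~D. Li-Huerta.
The plectic conjecture over local fields. arXiv:2208.09962.

\bibitem{MS} Y.~Matsushima and G.~Shimura.
On the cohomology groups attached to certain vector valued differential forms
on the product of the upper half planes. {\em Ann. of Math. (2)}, 78, 1963.

\bibitem{pan} L.~Pan.
Completed cohomology of Hilbert modular varieties below middle degree.
arXiv:2609.27310.

\bibitem{riehm} C.~Riehm.
The norm 1 group of a $\mathfrak p$-adic division algebra.
{\em Amer. J. Math.}, 92, 1970.

\bibitem{scholze} P.~Scholze.
On torsion in the cohomology of locally symmetric varieties.
{\em Ann. of Math. (2)}, 182, 2015.

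\bibitem{diamonds} P.~Scholze.
\'Etale cohomology of diamonds. arXiv:1709.07343.

\bibitem{SW} P.~Scholze and J.~Weinstein.
{\em Berkeley lectures on $p$-adic geometry}. Princeton Univ. Press, 2020.

\bibitem{serre} J.-P. Serre.
Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$.
{\em Ann. of Math. (2)}, 92:489--527, 1970.

\bibitem{strauch} M.~Strauch.
Geometrically connected components of Lubin--Tate deformation spaces with
level structures. {\em Pure Appl. Math. Q.}, 4, 2008.

\bibitem{TX} Y.~Tian and L.~Xiao.
On Goren--Oort stratification for quaternionic Shimura varieties.
{\em Compos. Math.}, 152, 2016.

\bibitem{zhang} M.~Zhang.
A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties.
arXiv:2309.05152.

\end{thebibliography}
\end{document}
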